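\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{remarks}[theorem]{Remarks}

\newcommand{\CA}{{\mathcal A}}
\newcommand{\CD}{{\mathcal D}}
\newcommand{\CH}{{\mathcal H}}
\newcommand{\CI}{{\mathcal I}}
\newcommand{\CO}{{\mathcal O}}
\newcommand{\CR}{{\mathcal R}}
\newcommand{\CS}{{\mathcal S}}
\newcommand{\CW}{{\mathcal W}}
\newcommand{\CZ}{{\mathcal Z}}
\newcommand{\DC}{{\mathbb C}}
\newcommand{\DN}{{\mathbb N}}
\newcommand{\DQ}{{\mathbb Q}}
\newcommand{\DZ}{{\mathbb Z}}
\newcommand{\bc}{{\mathbf c}}
\newcommand{\se}{{\mathsf e}}
\newcommand{\sh}{{\mathsf h}}
\newcommand{\sff}{{\mathsf f}}
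\newcommand{\End}{\operatorname{End}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Affine Kazhdan--Lusztig polynomials]{Kazhdan--Lusztig polynomials of affine Weyl groups are piecewise quasi-polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the coefficients of all Kazhdan--Lusztig polynomials of an affine Weyl group are given by finitely many polynomial formulas, whose domains are cut out by linear inequalities and congruences. The same holds for the inverse polynomials and for the structure constants of the Kazhdan--Lusztig basis. Then we prove that the coefficients $\mu(y,x)$ are unbounded in each of the types $\wt F_4$, $\wt E_6$, $\wt E_7$, $\wt E_8$, and in each of the types $\wt B_n$, $\wt C_n$, $\wt D_n$ with $n\geq 18$.
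\end{abstract}
\maketitle

\section{Introduction}

Kazhdan--Lusztig polynomials determine the characters of many objects in representation theory and geometry. They are defined by a recursion, and for an infinite Coxeter group it is not clear that this recursion has a solution that can be written down in finite terms. The purpose of this article is to show that it has one for every affine Weyl group.

Let $(\CW,\CS)$ be a Coxeter system. In \cite{Fie08} Fiebig identified Soergel's indecomposable bimodules with the sheaves $B(x)$ of Braden and MacPherson \cite{BMP} on the moment graph of $\CW$, and he determined their graded characters for universal Coxeter systems. For the real reflection representations considered in \cite{EW}, the character of $B(x)$ is now known to be the Kazhdan--Lusztig basis element $C_x=\sum_y h_{y,x}T_y$. What remains is to know the polynomials $h_{y,x}$ themselves. For affine Weyl groups they give, for example, the characters of the tilting modules for quantum groups at roots of unity \cite{Soe97,Soe98}.

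Suppose that $\CW$ is affine, and write its elements as $ut_\lambda$, with $u$ in the finite Weyl group and $t_\lambda$ a translation. Our main result (Theorem \ref{main}) is the following. \emph{For all $u,u'$, the set of triples $(\nu,\lambda,j)$ can be divided into finitely many pieces, each defined by linear inequalities and congruences, such that on each piece
$$
\text{the coefficient of $v^j$ in } h_{ut_\nu,\,u't_\lambda}
$$
is a polynomial in $(\nu,\lambda,j)$.} The same holds for the inverse Kazhdan--Lusztig polynomials and for the structure constants of the basis $\{C_x\}$. So all these data are contained in one finite table for each type. This table can be found by an algorithm, though we do not give a practical one.

Formulas of this kind were known for special elements and in small rank. For elements that are maximal in their double cosets under the finite Weyl group, the $h_{y,x}$ are Lusztig's $q$-analogues of weight multiplicities, which are alternating sums of partition functions \cite{Lus83,Kato}. The lowest two-sided cell is governed by these and by periodic patterns \cite{Lus80,Xi}. Libedinsky and Patimo gave formulas for all of $\wt A_2$ \cite{LP}, and large parts of $\wt B_2$ are treated in \cite{BBP}. For recent work on the second lowest cell see \cite{Par}. The difficulty in general lies with the elements that stay close to a wall of a Weyl chamber. Their patterns need not be periodic, and already in type $\wt B_2$ the $\CW$-graph is not locally finite \cite{Lus96}.

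The proof replaces induction on the length, which takes infinitely many steps, by induction on the two-sided cells, which takes finitely many. By the work of Bezrukavnikov and Ostrik \cite{Bez04,BO}, the elements of a cell correspond to irreducible representations of certain reductive groups. We use this to construct elements of the Hecke algebra that depend piecewise quasi-polynomially on the highest weight and agree with the $C_x$ modulo lower cells. Then we remove the error one cell at a time, using an explicit central element that annihilates all cells above a given one. Opdam's formula for the trace \cite{Opd} finally converts the result into the standard basis. The scheme of correcting stratum by stratum is familiar from the construction of intersection cohomology. Our projection onto a cell is closely related to the inverse of Lusztig's homomorphism to the asymptotic ring \cite{Lus87}, whose denominators are studied in \cite{BK,Daw}.

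In the last section we apply these results to the coefficients $\mu(y,x)$, the edge weights of the $\CW$-graph. They are known to be bounded on pairs of dominant elements \cite{CPS} and on the lowest two-sided cell \cite{SX}. We show that they are in general \emph{not bounded on a fixed affine Weyl group} (Corollary \ref{unbounded}). In type $\wt F_4$ there is even a single element $y$ such that $\mu(y,x)$ is unbounded as a function of $x$. Our criterion does not decide whether they are bounded in type $\wt A_n$.

\section{Semilinear sets and quasi-polynomials}

\subsection{Semilinear sets}
We write $\DN=\{0,1,2,\dots\}$.

\begin{definition}
A subset of $\DZ^n$ is \emph{semilinear} if it is a finite union of sets, each of which is defined by finitely many affine linear inequalities and congruences with integer coefficients. A map is \emph{semilinear} if its graph is. A function $f\colon P\to\DQ$ is \emph{piecewise quasi-polynomial} if $P$ is a finite disjoint union of semilinear sets on each of which $f$ agrees with a polynomial.
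\end{definition}

We consider a finite disjoint union of semilinear sets as a semilinear set by adding a coordinate. A set $a+\DN b_1+\dots+\DN b_r$ with linearly independent $b_i\in\DZ^n$ is called \emph{simplicial}.

\begin{theorem}[\cite{GS,ES,Woods}]\label{presburger}
\begin{enumerate}
\item Semilinear sets are closed under Boolean operations, products and projections.
\item A set is semilinear if and only if it is a finite disjoint union of simplicial sets.
\item If $A\subset P\times Q$ is semilinear and its fibres $A_p$ over $P$ are finite, then $p\mapsto |A_p|$ is piecewise quasi-polynomial.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{pqp}
\begin{enumerate}
\item A semilinear map is affine on each piece of a finite semilinear partition. In particular, it grows at most linearly, and pulling back along it preserves piecewise quasi-polynomials.
\item A piecewise quasi-polynomial with finitely many values has semilinear level sets.
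\item If $A\subset P\times Q$ is semilinear with finite fibres over $P$ and $f$ is piecewise quasi-polynomial on $A$, then so is $p\mapsto\sum_{q\in A_p}f(p,q)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), divide the graph into simplicial sets. The projection to the source is injective on each of them, hence on its affine span. Part (2) holds because a bounded polynomial on $\DN^r$ is constant. For (3) we can assume that $f$ is a monomial and that $A$ lies in one orthant. The absolute value of a coordinate $q_i$ is the number of integers in $[1,|q_i|]$. So after adding variables we are reduced to Theorem \ref{presburger}, (3).
\end{proof}

\subsection{Regular families}
Let $M$ be a free abelian group with a basis $\{e_q\}$ that is indexed by a semilinear set $Q$, and let $P$ be semilinear.

\begin{definition}
A family $(\xi_p)_{p\in P}$ in $M$ is \emph{regular} if the coefficient of $e_q$ in $\xi_p$ is a piecewise quasi-polynomial on $P\times Q$ that vanishes outside a semilinear subset with finite fibres over $P$.
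\end{definition}

Set $\CA=\DZ[v,v^{-1}]$. For a free $\CA$-module with basis $\{e_q\}$ we apply this definition to the $\DZ$-basis $\{v^je_q\}$.

By Theorem \ref{presburger} and Lemma \ref{pqp}, the following operations preserve regular families:
\begin{itemize}
\item sums, semilinear changes of the parameter, and gluing along a finite semilinear partition of $P$,
\item summation over the fibres of a semilinear map $P\to P'$ with finite fibres,
\item linear or bilinear maps whose values on the basis vectors form a regular family.
\end{itemize}
The last item includes the substitution $v\mapsto v^{-1}$ in the coefficients, and the truncation to the terms $v^je_q$ with $j\leq 0$. We will use these rules without further comment.

\subsection{Hilbert functions}
Reductive groups are complex and need not be connected. Their modules are rational.

\begin{lemma}\label{hilbert}
Let a reductive group $K$ act on a finitely generated commutative $\DZ^n$-graded algebra $R$, and let $M$ be a finitely generated graded $K$-equivariant $R$-module. Suppose that the homogeneous components of $M^K$ are finite dimensional. Then their dimension is a piecewise quasi-polynomial on $\DZ^n$ with semilinear support.
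\end{lemma}
\begin{proof}
By Hilbert's theorem, $R^K$ is a finitely generated algebra and $M^K$ is a finitely generated $R^K$-module. So $M^K$ is a graded quotient of a free module of finite rank over a polynomial ring with homogeneous generators. The standard monomials for a Gr\"obner basis form a basis of $M^K$. Their exponents form a semilinear set, and we apply Theorem \ref{presburger}.
\end{proof}

\section{The affine Hecke algebra}

\subsection{The Kazhdan--Lusztig basis}
Let $G$ be a simply connected simple complex group with root system $\Phi$, Weyl group $\CW_f$ and weight lattice $X$. For $\lambda$ in the set $X^+$ of dominant weights let $V_\lambda$ be the simple $G$-module of highest weight $\lambda$. From now on $\CW=\CW_f\ltimes X$. The subgroup $\CW_a=\CW_f\ltimes\DZ\Phi$ is a Coxeter group with a set $\CS$ of simple reflections, and every irreducible affine Weyl group arises in this way. We consider $\CW=\CW_f\times X$ as a semilinear set. Multiplication, inversion and the length function $l$ are semilinear maps.

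Let $\CH$ be the Hecke algebra of $\CW$. It has an $\CA$-basis $\{T_x\}_{x\in\CW}$ with $T_xT_y=T_{xy}$ if $l(xy)=l(x)+l(y)$, and $T_s^2=1+(v^{-1}-v)T_s$ for $s\in\CS$. The bar involution is given by $\ol v=v^{-1}$ and $\ol{T_x}=T_{x^{-1}}^{-1}$. The Kazhdan--Lusztig basis \cite{KL} consists of the bar invariant elements
$$
C_x=\sum_y h_{y,x}T_y,\qquad h_{x,x}=1,\quad h_{y,x}\in v\DZ[v]\ \text{ for } y\neq x.
$$
These are the elements $\tilde T_x$ and $C'_x$ of \cite{Fie08}. We have $C_{x\omega}=C_xT_\omega$ if $l(\omega)=0$, so the $h_{y,x}$ are just the Kazhdan--Lusztig polynomials of $\CW_a$. Let $\mu(y,x)$ be the coefficient of $v$ in $h_{y,x}$. For $s\in\CS$,
\begin{equation}\label{recursion}
C_xC_s=\begin{cases}(v+v^{-1})C_x&\text{if } xs<x,\\
C_{xs}+\sum_{y<x,\ ys<y}\mu(y,x)C_y&\text{if } xs>x.\end{cases}
\end{equation}
Write $C_xC_y=\sum_z b_{x,y,z}C_z$. The $b_{x,y,z}$ have non-negative coefficients \cite{Lus85}.

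\subsection{The centre and the trace}
Let $\nu\mapsto\theta_\nu$ be the homomorphism $X\to\CH^\times$ with $\theta_\nu=T_{t_\nu}$ for $\nu\in X^+$. For a finite dimensional $G$-module $V$ with weight spaces $V(\nu)$ set $\chi_V=\sum_\nu\dim V(\nu)\,\theta_\nu$. These elements are central and bar invariant \cite{Lus83}. We write $\chi_\lambda=\chi_{V_\lambda}$ and let $\CZ$ be the algebra with $\CA$-basis $\{\chi_\lambda\}_{\lambda\in X^+}$. For an indeterminate $z$ set
$$
\Lambda_V(z)=\sum_i(-z)^i\chi_{\bigwedge^iV},\qquad\text{so that}\qquad \Lambda_V(z)^{-1}=\sum_{n\geq 0}z^n\chi_{S^nV}.
$$

The Cartan product makes $\CR=\bigoplus_\lambda V_\lambda$ and $\CR'=\bigoplus_\lambda V_\lambda^\ast$ into finitely generated graded $G$-algebras.

\begin{lemma}\label{centre}
Products of regular families in $\CZ$ are regular. For fixed $V$ the family $(\chi_{S^nV})_{n\in\DN}$ is regular. The characters of the $V_\lambda$ form a regular family in $\DZ[X]$.
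\end{lemma}
\begin{proof}
Apply Lemma \ref{hilbert} to the $G$-invariants in $\CR\otimes\CR\otimes\CR'$ and in $S(V)\otimes\CR'$, and to $\CR$, graded by highest weight and by weight.
\end{proof}

Let $\tau\colon\CH\to\CA$ be the coefficient of $T_1$. It is a trace, and the coefficient of $T_y$ in $Y\in\CH$ is $\tau(YT_{y^{-1}})$. We need the following consequence of Opdam's formula for its generating function.

\begin{theorem}[\cite{Opd}]\label{opdam}
For each $Y\in\CH$ there is $f_Y\in\CA[X]$ such that
$$
\sum_{\nu\in X}\tau(\theta_\nu Y)\,e^{-\nu}=f_Y\prod_{\alpha\in\Phi^+}\frac{1}{(1-e^\alpha)(1-v^2e^\alpha)(1-v^{-2}e^\alpha)},
$$
where each factor is expanded in non-negative powers of $e^\alpha$.
\end{theorem}

The coefficients of the product count the solutions in $\DN$ of a system of linear equations. Hence $(\tau(\theta_\nu Y))_{\nu\in X}$ is a regular family in $\CA$.

\subsection{Two-sided cells}
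By a \emph{cell} we mean a two-sided cell of $\CW$. The cells are ordered in such a way that $b_{x,y,z}\neq0$ implies that the cell of $z$ is $\leq$ the cells of $x$ and of $y$. For a cell $\bc$ let $\CH_\bc$ be the corresponding subquotient of the $\CH$-bimodule $\CH$. It has the basis $\{C_z\}_{z\in\bc}$.

\begin{theorem}[\cite{Lus85,Lus87}]\label{cells}
There are finitely many cells. For each cell $\bc$ there are an integer $a=a(\bc)$ and a finite set $\CD_\bc\subset\bc\cap\CW_a$ with the following properties.
\begin{enumerate}
\item For $z\in\bc$ we have $v^ab_{x,y,z}\in\DZ[v]$. Its constant term $\gamma(x,y;z)$ vanishes unless $x,y\in\bc$.
\item The rule $t_xt_y=\sum_{z\in\bc}\gamma(x,y;z)t_z$ defines a ring $J_\bc$ with basis $\{t_z\}_{z\in\bc}$ and unit $\sum_{d\in\CD_\bc}t_d$. We have $\gamma(x,y;z)=\gamma(z,y^{-1};x)$.
\item The map $\phi_\bc\colon C_x\mapsto\sum_{d\in\CD_\bc,\,z\in\bc}b_{x,d,z}t_z$ is an algebra homomorphism $\CH\to J_\bc\otimes\CA$.
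\item Identify $\CH_\bc$ with $J_\bc\otimes\CA$ by $C_z\mapsto t_z$. Then $C_x$ acts on the left as $\phi_\bc(C_x)$, and on the right as $\sum_{d\in\CD_\bc,\,z\in\bc}b_{d,x,z}t_z$.
\end{enumerate}
\end{theorem}

\begin{theorem}[\cite{Lus89}; \cite{Bez09}, Theorem 4]\label{order}
There is a bijection $\bc\mapsto\CO_\bc$ between the cells and the nilpotent orbits of $G$, and $\bc'\leq\bc$ if and only if $\CO_{\bc'}\subset\ol{\CO_\bc}$.
\end{theorem}

Choose an $\mathfrak{sl}_2$-triple $(\se,\sh,\sff)$ with $\se\in\CO_\bc$ and let $F=F_\bc$ be its centralizer in $G$. This is a reductive group. For a $G$-module $V$, the eigenspace $V^j$ of $\sh$ with eigenvalue $j$ is an $F$-module.

A finite $F$-set $\Xi$ is \emph{centrally extended} if the stabilizer of each point comes with a central extension by $\DC^\times$, compatibly with the action of $F$. Equivariant vector bundles on $\Xi\times\Xi$ are then understood to be twisted by the difference of the two extensions. The following is the form of Lusztig's conjecture \cite[10.5]{Lus89} that is proved in \cite{Bez04,BO}.

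\begin{theorem}[\cite{Bez04,BO}]\label{BO}
There are a finite centrally extended $F$-set $\Xi$ and an isomorphism of $J_\bc$ with the Grothendieck ring of $F$-equivariant vector bundles on $\Xi\times\Xi$ under convolution, such that the $t_z$ correspond to the irreducible bundles. For each $G$-module $V$ we have
$$
\phi_\bc(\chi_V)=\sum_j(-v)^j[V^j],
$$
where $V^j$ is placed on the diagonal.
\end{theorem}

The sign in front of $v$ depends on conventions and plays no role below.

Choose a point in each $F$-orbit on $\Xi\times\Xi$. We obtain finitely many reductive groups $K$, each a central extension by $\DC^\times$ of a subgroup of finite index in $F$. Let $\Irr^1K$ be the set of simple $K$-modules on which $\DC^\times$ acts by the identity character. Then $\bc$ is identified with the disjoint union of the sets $\Irr^1K$. The representation ring $R(F)$ acts on $\CH_\bc$ by tensor products, and $\chi_V$ acts as $\sum_j(-v)^j[V^j]$.

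\section{Coordinates on a cell}

\subsection{Highest weights}
Let $K$ be one of the groups attached to $\bc$. Each $G$-module is a $K$-module via $K\to F\subset G$.

\begin{lemma}\label{rays}
The set $\Irr^1K$ is a finite disjoint union of sets $\{L_k\}_{k\in\DN^r}$, with pairwise distinct $L_k$, that have the following properties.
\begin{enumerate}
\item $L_k$ has a highest weight $\nu+k_1\omega_1+\dots+k_r\omega_r$, where the $\omega_i$ are linearly independent and $r\leq\rk F$.
\item There are finite dimensional $G$-modules $E_1,\dots,E_r$ such that $\bigoplus_kL_k$ is a finitely generated $K$-equivariant $\DN^r$-graded module over $S(E_1\oplus\dots\oplus E_r)$. Here the degree of $E_i$ is the $i$-th unit vector.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a maximal torus and a Borel subgroup $T\subset B$ of $K^\circ$. Let $U^-$ be the unipotent radical of the opposite Borel subgroup and $N$ the normalizer of the pair $(T,B)$ in $K$. The finite group $N/T$ acts on the dominant weights. By Clifford theory (cf.\ \cite{AHR}) the simple $K$-modules are, without repetition, the modules
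$$
L(\sigma)=\Ind_{N_\nu U^-}^K\sigma .
$$
Here $\nu$ runs over representatives of the orbits of dominant weights, $N_\nu$ is its stabilizer, and $\sigma$ runs over the finitely many simple $N_\nu$-modules on which $T$ acts by $\nu$.

We take the lexicographically smallest representatives. Those that restrict to the identity on $\DC^\times$ and have a given stabilizer $N'$ form a semilinear set. Divide it into simplicial sets $\nu+\DN\omega_1+\dots+\DN\omega_r$. Each $\omega_i$ is dominant, fixed by $N'$ and trivial on $\DC^\times$, so $r\leq\rk F$. A positive multiple of $\omega_i$ extends to a character of $N'$, namely to the determinant of $\Ind_T^{N'}\omega_i$. After a further subdivision we can therefore assume that each $\omega_i$ is a character of $N'$. The simple $N'$-modules of weight $\nu+\sum k_i\omega_i$ are then the modules $\sigma\otimes\prod\omega_i^{k_i}$, where $\sigma$ has weight $\nu$. We fix $\sigma$ and set $L_k=L(\sigma\otimes\prod\omega_i^{k_i})$. This gives the decomposition and (1).

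The module $\Ind_{N'U^-}^K\omega_i$ is a non-zero finite dimensional module for the reductive subgroup $K/\DC^\times$ of $G$. So it is a quotient of a $G$-module $E_i$. Evaluation at $1$ gives a non-zero $N'U^-$-equivariant map $\ell_i\colon E_i\to\omega_i$. Let $\epsilon\in E_i$ act on a function $f\in L_k$ by
$$
(\epsilon\cdot f)(g)=\ell_i(g^{-1}\epsilon)f(g),\qquad g\in K.
$$
This defines an equivariant module structure on $\bigoplus L_k$. Each of the multiplication maps $E_i\otimes L_k\to L_{k'}$ is non-zero, hence surjective. So the module is generated by $L_0$.
\end{proof}

We obtain a finite disjoint union $P_\bc$ of sets $\DN^r$ and a bijection $w\colon P_\bc\to\bc$. Regularity of a family in $\CH_\bc$ refers to the basis $\{C_{w(p)}\}_{p\in P_\bc}$. At this point we do not know that $w$ is a semilinear map to $\CW$.

\begin{lemma}\label{action}
If $\eta\in\CH_\bc$ and $(\xi_p)$ is a regular family in $\CZ$, then $(\xi_p\eta)$ is a regular family in $\CH_\bc$.
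\end{lemma}
\begin{proof}
It suffices to treat the family $(\chi_\lambda\eta)_{\lambda\in X^+}$, where $\eta$ is the basis vector that corresponds to some $L\in\Irr^1K$. Let $\{L_k\}$ be one of the sets of Lemma \ref{rays} for this $K$. The coefficient of $(-v)^j[L_k]$ in $\chi_\lambda\eta$ is
$$
\dim\bigl(L_k\otimes(V_\lambda^j)^\ast\otimes L^\ast\bigr)^K.
$$
Now apply Lemma \ref{hilbert} to the module $(\bigoplus L_k)\otimes\CR'\otimes L^\ast$ over the algebra $S(\bigoplus E_i)\otimes\CR'$, graded by $(k,\lambda,j)$.
\end{proof}

\subsection{Admissible families}

\begin{definition}
A family $(X_p)_{p\in P}$ in $\CH$ is \emph{admissible} if there are finitely many elements $Y_i\in\CH$ and regular families $(\xi_{i,p})_{p\in P}$ in $\CZ$ with $X_p=\sum_i\xi_{i,p}Y_i$.
\end{definition}

Admissible families are closed under sums, gluing and semilinear changes of the parameter. They are closed under products by Lemma \ref{centre}, and under the bar involution because $\ol{\chi_\lambda}=\chi_\lambda$. If $(X_q)_{q\in Q}$ is admissible and $(\sum_qm_{p,q}e_q)_{p\in P}$ is a regular family in the free $\CA$-module on $Q$, then $(\sum_qm_{p,q}X_q)_{p\in P}$ is admissible.

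\begin{proposition}\label{lift}
There is an admissible family $(X_p)_{p\in P_\bc}$ such that $X_p-C_{w(p)}$ is a combination of elements $C_z$ from cells $<\bc$.
\end{proposition}
\begin{proof}
We can treat each set $\{L_k\}_{k\in\DN^r}$ of Lemma \ref{rays} separately. For an $F$-module $E$ set $\Lambda^F_E(z)=\sum_i(-z)^i[\bigwedge^iE]\in R(F)[z]$. The Koszul complex of the finitely generated module $\bigoplus L_k$ is $K$-equivariant and has finite dimensional homology. Its Euler characteristic shows that
$$
\prod_{i=1}^r\Lambda^F_{E_i}(z_i)\cdot\sum_k[L_k]\,z^k
$$
is a polynomial in $z=(z_1,\dots,z_r)$.

Choose $m$ such that the eigenvalues of $\sh$ on all $E_i$ lie in $[-m,m]$, and set
$$
\Pi(z)=\prod_{i=1}^r\ \prod_{n=-m}^{m}\Lambda_{E_i}\bigl((-v)^nz_i\bigr)\in\CZ[z].
$$
It acts on $\CH_\bc[[z]]$ as $\prod_{i,n,j}\Lambda^F_{E_i^j}((-v)^{n+j}z_i)$. The factors with $n=-j$ multiply to $\prod_i\Lambda^F_{E_i}(z_i)$. Hence $\Pi(z)\sum_kC_{w(k)}z^k$ is a polynomial in $\CH_\bc[z]$. Lift its coefficients to the span of $\{C_x\}_{x\in\bc}$ in $\CH$ to get $Y(z)\in\CH[z]$, and define $X_k$ by
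$$
\sum_kX_kz^k=\Pi(z)^{-1}Y(z).
$$
The coefficients of $\Pi(z)^{-1}$ form a regular family by Lemma \ref{centre}, so $(X_k)$ is admissible. Each $X_k$ lies in the ideal spanned by the cells $\leq\bc$, and its image in $\CH_\bc$ is $C_{w(k)}$.
\end{proof}

\section{Projection onto a cell}

\subsection{Central annihilators}
For $\eta\in\CH_\bc$ let $\val\eta$ be the smallest $j$ such that some $v^jC_z$ occurs in $\eta$, and set $\val0=\infty$.

\begin{lemma}\label{annihilator}
Let $\bc<\bc'$. There are a $G$-module $E$ and an integer $m$ with the following properties.
\begin{enumerate}
\item $\Lambda_E(v^{2m})$ annihilates $\CH_{\bc'}$.
\item The elements $v^{2mn}\chi_{\bigwedge^nE}$ and $v^{2mn}\chi_{S^nE}$ raise $\val$ on $\CH_\bc$ by at least $n$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $(\se,\sh,\sff)$ and $(\se',\sh',\sff')$ be the triples for $\bc$ and $\bc'$, chosen with $\sh$ and $\sh'$ dominant. The largest eigenvalue $\lambda(\sh)$ of $\sh$ on $V_\lambda$ is the largest $j$ such that $\se^j\neq0$ on $V_\lambda$. By Theorem \ref{order}, $\se$ lies in the closure of the orbit of $\se'$. So $\lambda(\sh)\leq\lambda(\sh')$ for all $\lambda\in X^+$. A nilpotent orbit is determined by its dominant element $\sh$, so the inequality is strict for some $\lambda$. Set $m=\lambda(\sh')$ and $E=\End V_\lambda$.

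The operator $(\sff')^m\in E$ is non-zero, is fixed by $F_{\bc'}$ and has $\sh'$-weight $-2m$. It spans a direct summand of the $F_{\bc'}$-module $E^{-2m}$. This summand contributes the factor $1-v^{2m}(-v)^{-2m}=0$ to the action of $\Lambda_E(v^{2m})$ on $\CH_{\bc'}$, which proves (1). The eigenvalues of $\sh$ on $E$ are at least $-2\lambda(\sh)>-2m$, which proves (2).
\end{proof}

Fix $\bc$, and let $D\in\CZ$ be the product of the elements $\Lambda_E(v^{2m})$ over all cells $\bc'>\bc$. (For the largest cell, $D=1$.) On $\CH_\bc$ it acts as the identity plus an operator that raises $\val$. So it preserves $\val$, and it is invertible on the completion of $\CH_\bc$ with respect to $\val$. The inverse is
\begin{equation}\label{inverse}
D^{-1}=\sum_n\Sigma_n,\qquad \Sigma_n=\prod_{\bc'>\bc}v^{2m_{\bc'}n_{\bc'}}\chi_{S^{n_{\bc'}}E_{\bc'}},
\end{equation}
where $n=(n_{\bc'})$ runs over tuples in $\DN$. The family $(\Sigma_n)$ is regular, and $\Sigma_n$ raises $\val$ by at least $|n|=\sum n_{\bc'}$.

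Let $\CI\subset\CH$ be the two-sided ideal spanned by the cells that are not $>\bc$. The bimodule $\CH/\CI$ has a filtration whose subquotients are the $\CH_{\bc'}$ with $\bc'>\bc$. Hence $D\CH\subset\CI$. Since $\CH_\bc$ is a quotient of $\CI$, we can define a bimodule homomorphism
$$
\pi\colon\CH\to\CH_\bc,\qquad \pi(Y)=\text{the image of $DY$ in $\CH_\bc$}.
$$

\begin{proposition}\label{projection}
\begin{enumerate}
\item If $x\in\bc$, then $\pi(C_x)=D\cdot C_x$. If the cell of $x$ is not $\geq\bc$, then $\pi(C_x)=0$.
\item If $x\notin\bc$, then $\val\pi(C_x)\geq1$.
\end{enumerate}
\end{proposition}
\begin{proof}
Part (1) is clear. Set $a=a(\bc)$ and $\varepsilon=\sum_{d\in\CD_\bc}C_d$. The sum of the $t_d$ is the unit of $J_\bc$, so for $z\in\bc$ the element $C_z\varepsilon-v^{-a}C_z$ of $\CH_\bc$ has $\val>-a$. Hence
$$
\val(\eta\varepsilon)=\val\eta-a\qquad\text{for all }\eta\in\CH_\bc.
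$$
Now let $x\notin\bc$. The element $C_x\varepsilon$ lies in the span of the cells $\leq\bc$. Its image $\eta'\in\CH_\bc$ satisfies $\val\eta'>-a$ by Theorem \ref{cells}, (1). We have $\pi(C_x)\varepsilon=\pi(C_x\varepsilon)=D\eta'$, and therefore $\val\pi(C_x)-a=\val\eta'>-a$.
\end{proof}

\begin{remark}
Let $G=\mathrm{SL}_2$ and $\CS=\{s,t\}$. For the lower of the two cells we can take $E=\End\DC^2$ and $m=1$. Then
\begin{align*}
D&=(1-v^2)^2(1-v^2\theta_\alpha)(1-v^2\theta_{-\alpha})\\
&=(1-v^2)^2\bigl((v+v^3)(C_s+C_t)-v^2(C_{st}+C_{ts})\bigr).
\end{align*}
So $C_1$ does not occur in $D$, and $\val\pi(C_1)=1$.
\end{remark}

\subsection{The component in a cell}
The \emph{$\bc$-component} of $\sum_zm_zC_z\in\CH$ is $\sum_{z\in\bc}m_zC_z\in\CH_\bc$.

\begin{proposition}\label{component}
Let $(X_p)$ be admissible. For each $p$ let $X'_p$ be either $0$ or an element $C_x$ with $x\notin\bc$. Suppose that no cell $>\bc$ occurs in any $X_p-X'_p$. Then the $\bc$-components $\eta_p$ of the $X_p$ form a regular family in $\CH_\bc$.
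\end{proposition}

Note that we assume nothing about the dependence of $X'_p$ on $p$.

\begin{proof}
By Proposition \ref{projection} we have $\pi(X_p)=D\eta_p+\pi(X'_p)$ and $\val\pi(X'_p)\geq1$. So $\eta_p$ and $D^{-1}\pi(X_p)$ have the same terms $v^jC_z$ with $j\leq0$.

Write $X_p=\sum_i\xi_{i,p}Y_i$. By Lemmas \ref{centre} and \ref{action}, the family
$$
\Sigma_n\pi(X_p)=\sum_i(\Sigma_n\xi_{i,p})\,\pi(Y_i),
$$
with parameter $(p,n)$, is regular, and so is $(\pi(X_p))$. Let $A$ be a semilinear set of triples $(p,j,q)$, with finite fibres over $p$, that contains the support of the latter family. Only those $n$ in (\ref{inverse}) contribute to the terms with $j\leq0$ that satisfy $|n|\leq-j'$ for some $(p,j',q)\in A$. The pairs $(p,n)$ with this property form a semilinear set with finite fibres over $p$. Summing over these fibres and truncating, we see that the parts of the $\eta_p$ with $j\leq0$ form a regular family.

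The elements $X'_p$ are bar invariant, so the family $(\ol{X_p})$ satisfies the same assumptions. Hence the parts of the $\eta_p$ with $j\geq0$ form a regular family as well.
\end{proof}

\section{The Kazhdan--Lusztig basis}

\subsection{Induction on the cells}

\begin{proposition}\label{admissible}
\begin{enumerate}
\item For each cell $\bc$ the family $(C_{w(p)})_{p\in P_\bc}$ is admissible.
\item For each admissible family and each cell $\bc$, the $\bc$-components form a regular family.
\end{enumerate}
\end{proposition}
\begin{proof}
We prove (1), assuming that it holds for all cells $<\bc$. Enumerate these cells as $\bc_1,\dots,\bc_n$ in such a way that $\bc_i>\bc_j$ implies $i<j$. We construct admissible families $(X^{(i)}_p)$ such that only the cells $\bc_i,\dots,\bc_n$ occur in $X^{(i)}_p-C_{w(p)}$. Proposition \ref{lift} gives $(X_p^{(1)})$.

Suppose that $(X_p^{(i)})$ is constructed. We apply Proposition \ref{component} to the cell $\bc_i$, with $X'_p=C_{w(p)}$. It shows that the $\bc_i$-components $\sum_{q\in P_{\bc_i}}m_{p,q}C_{w(q)}$ of the $X_p^{(i)}$ form a regular family. By the inductive assumption,
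$$
X_p^{(i+1)}=X_p^{(i)}-\sum_{q\in P_{\bc_i}}m_{p,q}C_{w(q)}
$$
is admissible, and it has the required property. Finally $X^{(n+1)}_p=C_{w(p)}$.

For (2) we go through all cells in the same way, beginning with the largest. At each step we apply Proposition \ref{component} with $X'_p=0$ and subtract the component, which is admissible by (1).
\end{proof}

\subsection{The standard basis}

\begin{lemma}\label{standard}
\begin{enumerate}
\item The family $(T_x)_{x\in\CW}$ is admissible.
\item If $(X_p)_{p\in P}$ is admissible, then $(\tau(X_pT_x))_{(p,x)\in P\times\CW}$ is a regular family in $\CA$.
\end{enumerate}
\end{lemma}
\begin{proof}
Each $x\in\CW$ has the form $ut_\kappa u'$ with $u,u'\in\CW_f$ and $\kappa\in X^+$. If we take the first possible pair $(u,u')$ in some fixed order, then $x\mapsto(u,\kappa,u')$ is semilinear. Fix reduced expressions for $u$ and $u'$, and pass from $t_\kappa$ to $x$ one simple reflection at a time. Each step multiplies the standard basis element by $T_s$ or by $T_s^{-1}$, according to whether the length goes up or down, and this is a semilinear condition. So $\CW$ is a finite disjoint union of semilinear sets on each of which
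$$
T_x=Y'\,\theta_{\kappa(x)}\,Y''
$$
with constant $Y',Y''\in\CH$.

Let $\varpi$ be a fundamental weight. Then $1-z\theta_\varpi$ divides $\Lambda_{V_\varpi}(z)$. So $\sum_kz^k\theta_{k\varpi}$ is the product of $\Lambda_{V_\varpi}(z)^{-1}$ with an element of $\CH[z]$, and $(\theta_{k\varpi})_{k\in\DN}$ is admissible. Taking products we get (1).

For (2) it suffices to treat $X_\lambda=\chi_\lambda Y$ with a fixed $Y$. On each of the above subsets of $\CW$ we have
$$
\tau(\chi_\lambda YT_x)=\sum_\nu\dim V_\lambda(\nu)\ \tau\bigl(\theta_{\nu+\kappa(x)}\,Y''YY'\bigr).
$$
This is regular by Lemma \ref{centre} and Theorem \ref{opdam}.
\end{proof}

\subsection{The main theorem}
Define the inverse polynomials $h^{y,x}$ by $T_x=\sum_yh^{y,x}C_y$.

\begin{theorem}\label{main}
\begin{enumerate}
\item The coefficient of $v^j$ in $h_{y,x}$ is a piecewise quasi-polynomial function of $(y,x,j)\in\CW\times\CW\times\DZ$.
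\item For each cell $\bc$ the bijection $w\colon P_\bc\to\bc\subset\CW$ is semilinear.
\item The coefficients of $v^j$ in $h^{y,x}$ and in $b_{x,y,z}$ are piecewise quasi-polynomial functions of $(y,x,j)$ and of $(x,y,z,j)$, respectively.
\end{enumerate}
\end{theorem}
\begin{proof}
We have $h_{y,w(p)}=\tau(C_{w(p)}T_{y^{-1}})$. By Proposition \ref{admissible} and Lemma \ref{standard}, its coefficient of $v^j$ is piecewise quasi-polynomial in $(y,p,j)$. For $j=0$ this function is the indicator function of the graph of $w$. So Lemma \ref{pqp}, (2) shows that the graph is semilinear, which proves (2). Then the inverse of $w$ is semilinear too, and pulling back along it gives (1).

It also follows that $(C_x)_{x\in\CW}$ is admissible, and hence so is $(C_xC_y)$. The family $(T_x)$ is admissible by Lemma \ref{standard}. So (3) follows from Proposition \ref{admissible}, (2).
\end{proof}

\begin{remarks}
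\begin{enumerate}
\item The parabolic polynomials of \cite{Soe97} for a finite parabolic subgroup are finite sums of terms $\pm v^ih_{uy,x}$. So their coefficients are piecewise quasi-polynomial as well. Whenever the character formula of \cite{Soe97,Soe98} holds, the same is therefore true for the multiplicities of Weyl modules in the tilting modules of a quantum group at a fixed root of unity, including the weights near the walls.
\item Divide the pieces into simplicial sets and sum. It follows that for fixed $u,u'\in\CW_f$ the generating function of the polynomials $h_{ut_\nu,u't_\lambda}$, with $\nu$ and $\lambda$ each running through a Weyl chamber, is rational. Its denominator is a product of binomials.
\item The table of formulas in Theorem \ref{main}, (1) is computable from the root system. The operations of Theorem \ref{presburger} are effective, and one can decide whether a piecewise quasi-polynomial vanishes by restricting it to simplicial sets. So one can decide whether a given table has the correct values for $l(x)=0$ and satisfies the recursion (\ref{recursion}), which determines the $h_{y,x}$. By the theorem, a search through all tables terminates.
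\end{enumerate}
\end{remarks}

\section{Growth of the $\mu$-coefficients}

For a cell $\bc$ let $\varphi(\bc)$ be the dimension of the flag variety of $F_\bc^\circ$, and let $\beta(\bc)$ be the dimension of a Borel subgroup of $F_\bc^\circ$. Thus $\beta(\bc)=\varphi(\bc)+\rk F_\bc$. For non-negative functions we write $f\ll g$ if $f$ is bounded by a multiple of $g$, with a constant that depends only on $G$.

\subsection{Ranks}
In the notation of Theorem \ref{BO}, send a bundle on $\Xi\times\Xi$ to the matrix of its ranks. This is a ring homomorphism $\rho$ from $J_\bc$ to the ring of integer $\Xi\times\Xi$-matrices. For a matrix $A$ with non-negative entries let $\|A\|$ be the sum of its entries. Then $\|AA'\|\leq\|A\|\,\|A'\|$. For $z\in\bc$ set $\delta(z)=\|\rho(t_z)\|\geq1$.

\begin{lemma}\label{ranks}
\begin{enumerate}
\item For $L\geq1$ we have $\sum_{z\in\bc,\ l(z)\leq L}\delta(z)\ll L^{\beta(\bc)}$.
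\item For $y\in\bc$ and $s\in\CS$ we have
$$
\sum_{z\in\bc}b_{y,s,z}(1)\,\delta(z)\ll\delta(y),\qquad\sum_{z\in\bc}b_{y,s,z}(1)\ll1.
$$
\end{enumerate}
\end{lemma}
\begin{proof}
By Theorem \ref{main}, (2), an element $z=w(k)$ with $l(z)\leq L$ has coordinates $k_i\ll L$. By Lemma \ref{rays} there are $\ll L^{\rk F_\bc}$ such elements. By Weyl's dimension formula each of them has $\delta(z)\ll L^{\varphi(\bc)}$. This proves (1).

By Theorem \ref{cells}, (4), it suffices to prove the estimates in (2) with $\gamma(y,x;z)$ in place of $b_{y,s,z}(1)$, for each of finitely many $x\in\bc$. We have $\sum_z\gamma(y,x;z)\delta(z)\leq\delta(y)\delta(x)$. If $\gamma(y,x;z)\neq0$, then $t_y$ occurs in $t_zt_{x^{-1}}$, so $\delta(y)\leq\delta(z)\delta(x^{-1})$. Hence $\sum_z\gamma(y,x;z)\leq\delta(x)\delta(x^{-1})$.
\end{proof}

Fix a point of $\Xi$ with stabilizer $F_1\supset F_\bc^\circ$. The twist is trivial on the diagonal, so the bundles on the corresponding diagonal orbit span a subring $R(F_1)\subset J_\bc$. For a simple $F_1$-module $V$ let $x_V\in\bc$ be the corresponding element. The proof of the next lemma uses the standard fact that the number of summands of $V^{\otimes n}$ grows like $(\dim V)^n$ (cf.\ \cite{COT}).

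\begin{lemma}\label{flow}
Let $\bc'\leq\bc$, and let $V$ be a simple $F_1$-module. Then
$$
\dim V\leq\sum_{d\in\CD_{\bc'}}\ \sum_{z\in\bc'}b_{x_V,d,z}(1)\,\delta(z).
$$
\end{lemma}
\begin{proof}
Compose $\phi_{\bc'}$ with the specialization $v=1$ and with the rank homomorphism of $J_{\bc'}$. This gives a finite dimensional representation of $\CH$ in which each $C_x$ acts by a matrix $A_x$ with entries in $\DN$. The right hand side of the claim is $\|A_{x_V}\|$.

If $A_x=0$, then $A_z=0$ for every $C_z$ that occurs in a product $C_yC_xC_{y'}$, by positivity. On the other hand, $A_z\neq0$ for $z\in\bc'$, since $b_{z,d,z}\neq0$ for some $d\in\CD_{\bc'}$. As $\bc'\leq\bc$, it follows that $\|A_z\|\geq1$ for all $z\in\bc$.

Write $t_{x_V}^n=\sum_zN_zt_z$. By positivity, the coefficient of $C_z$ in $C_{x_V}^n$ is at least $N_z$ at $v=1$. Therefore
$$
\|A_{x_V}\|^n\geq\|A_{x_V}^n\|\geq\sum_zN_z .
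$$
The last sum is the number of simple summands of $V^{\otimes n}$. Their highest weights grow at most linearly in $n$, so their dimensions are bounded by a polynomial in $n$. Now take $n$-th roots and let $n\to\infty$.
\end{proof}

\subsection{A criterion}

\begin{theorem}\label{growth}
Let $\bc'<\bc$ be cells with no cell strictly between them, and suppose that $\varphi(\bc)>\beta(\bc')$. Let $M(L)$ be the maximum of $\mu(y,x)$ over all $y\in\bc'$ and $x\in\bc$ of length at most $L$. Then
$$
M(L)\gg L^{\varphi(\bc)-\beta(\bc')}\qquad\text{for all sufficiently large }L.
$$
\end{theorem}
\begin{proof}
Choose a simple $F_1$-module $V$ whose highest weight is $n$ times the sum of the positive roots of $F_\bc^\circ$, where $n\geq1$. Then $\dim V\geq n^{\varphi(\bc)}$, and $l(x_V)\ll n$ by Lemma \ref{rays} and Theorem \ref{main}, (2).

Let $d\in\CD_{\bc'}$ and choose a reduced expression $d=s_1\cdots s_r$. The element $C_d$ occurs in $C_{s_1}\cdots C_{s_r}$. By positivity, $b_{x_V,d,z}(1)$ is at most
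$$
\sum\ \prod_{i=1}^rb_{y_{i-1},s_i,y_i}(1),
$$
where the sum is over all sequences $x_V=y_0,y_1,\dots,y_r=z$. The cells decrease along a sequence that contributes. So for $z\in\bc'$ such a sequence first stays in $\bc$, then passes to $\bc'$ in one step, and then stays in $\bc'$. All its members have length at most $L$, for some $L\ll n$.

We estimate the three parts. By Lemma \ref{ranks}, (2), the total weight of the initial segments in $\bc$ is $\ll1$. By (\ref{recursion}), the step from $\bc$ to an element $y\in\bc'$ has weight at most $\max(1,M(L))$. By Lemma \ref{ranks}, (2) again, the final segments that start at $y$, weighted with $\delta(z)$, contribute $\ll\delta(y)$. Together with Lemma \ref{flow} and Lemma \ref{ranks}, (1) this gives
$$
n^{\varphi(\bc)}\ll\max(1,M(L))\sum_{y\in\bc',\ l(y)\leq L}\delta(y)\ll\max(1,M(L))\,n^{\beta(\bc')}.
$$
Since $M$ is non-decreasing, the claim follows.
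\end{proof}

\begin{corollary}\label{unbounded}
The coefficients $\mu(y,x)$ are unbounded on each of the affine Weyl groups of type $\wt F_4$, $\wt E_6$, $\wt E_7$, $\wt E_8$, and on each of those of type $\wt B_n$, $\wt C_n$, $\wt D_n$ with $n\geq18$. In type $\wt F_4$ there is an element $y$ such that $\sup_x\mu(y,x)=\infty$.
\end{corollary}
\begin{proof}
In each row of the following table the orbit $\CO_{\bc'}$ has codimension two in the closure of $\CO_\bc$. Nilpotent orbits have even dimension, so by Theorem \ref{order} no cell lies strictly between $\bc'$ and $\bc$. The orbits and their reductive centralizers can be found in \cite[Chapter 13]{Car}. We write $T_2$ for a torus of rank two.
$$
\begin{array}{c|c|c|c|c|c|c}
G&\CO_\bc&\CO_{\bc'}&F_\bc^\circ&F_{\bc'}^\circ&\varphi(\bc)&\beta(\bc')\\ \hline
F_4&B_3&F_4(a_3)&A_1&1&1&0\\
E_6&D_4&D_4(a_1)&A_2&T_2&3&2\\
E_7&D_4&D_4(a_1)&C_3&3A_1&9&6\\
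E_8&D_4&D_4(a_1)&F_4&D_4&24&16\\
\mathrm{Sp}_{2n}&(\zeta,3^6)&(\zeta,3^4,2^3)&C_3&C_2+A_1&9&8\\
\mathrm{Spin}_{2n+1}&(\zeta,4^6)&(\zeta,4^4,3^2,1^2)&C_3&C_2+T_2&9&8\\
\mathrm{Spin}_{2n}&(\zeta,4^6)&(\zeta,4^4,3^2,1^2)&C_3&C_2+T_2&9&8
\end{array}
$$
In the last three rows $\zeta$ stands for the parts $(2n-18)$, $(2n-23)$ and $(2n-29,5)$, respectively. Now apply Theorem \ref{growth}.

In type $\wt F_4$ the group $F_{\bc'}$ is finite, so $\bc'$ is finite by Theorem \ref{BO}. This proves the last claim.
\end{proof}

\end{document}
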